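\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem}

\newtheorem{defi}{Definition}[section]
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{rk}[defi]{Remark}
\newtheorem{ex}[defi]{Example}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Exp}{\mathbf{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Urec}{\mathcal{U}_{\mathrm{rec}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bG}{\overline{\mathcal{G}}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Ed}{\mathcal{E}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\core}{\phi^\circ}

\title{The Gibbs phase rule for particle systems with isotropic pair interactions}
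\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study mixtures of $c\geq1$ species of particles in $\R^d$, $d\geq2$, interacting through radial pair potentials of fixed finite range, with a repulsive singularity at the origin. We prove the Gibbs phase rule for a generic smooth potential. With phases counted modulo isometries, more than $c+2$ phases never coexist, and the set of temperatures and activities where $p$ phases coexist has Hausdorff dimension at most $c+2-p$. No many-body or long-range perturbation is used, and there is no restriction on temperature or density. The main step is to show that, for a generic potential, an isometry invariant Gibbs measure is determined by its pair correlation function. As an application, for one species and almost all parameters, the large deviation rate function of the empirical field modulo isometries has a single zero.
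\end{abstract}

\maketitle

\section{Introduction}

We are interested in counting the equilibrium phases of particle systems with three properties:
\begin{enumerate}[label=(\alph*)]
\item the particles move in the continuum and are described by a Gibbs measure;
\item they interact in pairs;
\item their interaction is invariant under translations and rotations.
\end{enumerate}
For translation invariant systems of mean-field type, Reygner~\cite{Rey18} showed that the equilibrium large deviations are naturally stated in the orbit space of the symmetry group, with the free energy as rate function. For interactions of order one in a volume proportional to the number of particles, the corresponding principle is due to Georgii~\cite{Geo94,Geo95}. In both cases the typical behaviour is described by the zeros of the rate function, and the principle does not say how many zeros remain once the symmetries have been factored out. In the rank-based model of~\cite{Rey18} there is exactly one. We address this question for interactions of order one and finite range.

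The expected answer is the \emph{phase rule} of Gibbs: in a mixture of $c$ species, the coexistence of $p$ phases leaves $c+2-p$ degrees of freedom. A pure substance should thus have one phase at almost every point of its phase diagram, two along curves, three at triple points, and never four. Since coincidences can be engineered, the rule is a statement on generic interactions.

Two rigorous approaches are available. Pirogov--Sinai theory~\cite{PS75} gives a detailed picture, but only in perturbative regimes. The convexity approach of Gallavotti and Miracle-Sol\'e~\cite{GM67} and Ruelle~\cite{Rue67}, developed by Israel~\cite{Isr79} and Israel and Phelps~\cite{IP84}, applies at all temperatures and gives generic uniqueness and bounds on Hausdorff dimensions; see also~\cite{Rue77}. It is set in spaces of \emph{many-body} interactions, for a basic reason: two states are separated by adding to the Hamiltonian an observable on which they differ. In the largest of these spaces, moreover, generic phase diagrams contain no transition at all~\cite{Isr86}.

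Within a space of pair potentials, convexity only shows that coexisting phases generically have the same pair correlation function. This is far from showing that they coincide, because very different structures can share their pair correlations. This phenomenon is known in crystallography as \emph{homometry}~\cite{BG09}. By Henderson's theorem~\cite{Hen74}, proved in infinite volume by Frommer, Hanke and Jansen~\cite{FHJ19}, the density and the pair correlation function determine the \emph{potential}. The theorem does not tell two phases of the same potential apart, and it is left open in~\cite[Section~4]{FHJ19} whether two such phases with equal pair correlations have even the same density. We are not aware of an earlier non-perturbative proof of the phase rule, or of generic uniqueness, in a space of radial pair potentials.

Our first main result, Theorem~\ref{theo:rule}, is the phase rule for generic smooth radial pair potentials of a fixed finite range. It rests on the second one, Theorem~\ref{theo:rec}, which rules out homometry: for a generic potential, at every temperature and activity, the pair correlation function determines the isometry invariant Gibbs measure. The reason is that small oscillations of the potential produce oscillations of the pair correlation function, whose amplitudes are values of higher correlation functions. In Corollary~\ref{cor:LDP}, we deduce that the rate function in the quotient space typically has a single zero.

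\subsection*{Outline of the article} Section~\ref{s:main} defines the model and states the results. Section~\ref{s:osc} studies the effect of a small oscillating potential, and Section~\ref{s:pf} derives the two theorems. Section~\ref{s:appl} contains the application to large deviations. The a priori estimates, which are of a standard nature, are proved in Appendix~\ref{s:app}.

\section{Notations and main results}\label{s:main}

\subsection{Spaces of configurations and potentials} We fix $d\geq2$ and $c\geq1$. A particle is an element $x$ of $E:=\R^d\times\{1,\dots,c\}$. We write $a(x)$ for its species, $x-y$ for a difference of positions, and $\dd x$ for the product of the Lebesgue and counting measures. Configurations $\omega$ are locally finite counting measures on $E$, with the vague topology. The isometries of $\R^d$ act on the positions.

We fix a radial function $\core:\R^d\to[0,+\infty]$, smooth away from $0$ and vanishing for $|x|\geq1$, with $\core(0)=+\infty$. We assume that it satisfies:
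\begin{enumerate}[label=(RC)]
\item repulsive core: $|x|^d\core(x)\to+\infty$ as $x\to0$, and for each $r\geq1$ there is $C_r$ such that $|\nabla^r\core|\leq C_r(1+\core)^{C_r}$.
\end{enumerate}
Then $e^{-\beta\core}$ is smooth on $\R^d$, with derivatives bounded locally uniformly in $\beta>0$.

Let $\U$ be the space of symmetric arrays $u=(u_{ab})_{1\leq a,b\leq c}$ of smooth radial functions on $\R^d$ which vanish for $|x|\geq1$. With the $C^\infty$ topology, it is a separable Fr\'echet space. A subset of $\U$ is \emph{residual} if it contains a dense $G_\delta$ set. For $u\in\U$ we write $u(x,y):=u_{a(x)a(y)}(x-y)$ and define the pair potential
\[
\phi_u(x,y):=\core(x-y)+u(x,y).
\]
The thermodynamic parameters are the inverse temperature and the activities,
\[
\theta=(\beta,z_1,\dots,z_c)\in\Theta:=(0,+\infty)^{c+1}.
\]

\subsection{Gibbs measures and phases} For $x\in E^n$ and $y\in E$, set
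\[
z^x:=\prod_iz_{a(x_i)},\qquad U_u(x):=\sum_{i<j}\phi_u(x_i,x_j),\qquad b_u(y,\omega):=\prod_{y'\in\omega}e^{-\beta\phi_u(y,y')}.
\]
Let $\G(u,\theta)$ be the set of translation invariant Gibbs measures with finite intensity, and $\bG(u,\theta)$ the subset of isometry invariant ones. We recall that the Dobrushin--Lanford--Ruelle equations are equivalent to the Georgii--Nguyen--Zessin equations~\cite{NZ79}: for all $n\geq1$ and $F\geq0$,
\begin{equation}\label{eq:GNZ}
\Exp_P\sum^{\neq}_{x_1,\dots,x_n\in\omega}F(x,\omega\setminus x)=\int_{E^n}z^xe^{-\beta U_u(x)}\,\Exp_P\Big[F(x,\omega)\prod_ib_u(x_i,\omega)\Big]\dd x .
\end{equation}
The case $n=1$ implies the others. The correlation functions of $P$ are therefore
\begin{equation}\label{eq:rho}
\rho^P_n(x)=z^xe^{-\beta U_u(x)}m_P(x),\qquad m_P(x):=\Exp_P\prod_ib_u(x_i,\omega).
\end{equation}
For $P\in\bG(u,\theta)$, the \emph{pair function} $g^P_{ab}(r)$ is the value of $\rho_2^P$ at two particles of species $a$ and $b$ at distance $r$.

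\begin{lem}[A priori estimates]\label{lem:apriori}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Let $t,R>0$. The expectation $\Exp_Pe^{t\omega(B)}$ is bounded uniformly over balls $B$ of radius $R$ and over $P\in\G(u,\theta)$, as long as $\|u\|_\infty$ is bounded and $\theta$ stays in a compact set.
\item If $(u_j,\theta_j)\to(u,\theta)$ and $P_j\in\bG(u_j,\theta_j)$, then a subsequence of $P_j$ converges weakly to some $P\in\bG(u,\theta)$. Along it, each correlation function converges pointwise and boundedly.
\end{enumerate}
\end{lem}

The proof is in Appendix~\ref{s:app}. Any derivative of $b_u(\cdot,\omega)$ at $x$ is bounded by $Ce^{C\omega(B(x,1))}$. Hence $m_P$ and $\rho_n^P$ are smooth, with bounded derivatives.

\begin{defi}[Phases]
A \emph{phase} at $(u,\theta)$ is an orbit, under the orthogonal group $O(d)$, of an element of $\G(u,\theta)$ which is ergodic under translations. We denote by $\Theta_p(u)$ the set of $\theta\in\Theta$ at which there are at least $p$ phases.
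\end{defi}

Thus all the orientations of a crystal count as one phase. We write $\overline P$ for the average of $P$ over $O(d)$.

\begin{ex}[Lennard-Jones potential]
Let $d=3$, $c=1$, and let $\chi_0\geq0$ be a smooth radial cutoff, equal to $1$ near $0$ and supported in the unit ball. The potential $(|x|^{-12}-|x|^{-6})\chi_0$ corresponds to $\core=(|x|^{-12}-|x|^{-6}+1)\chi_0$ and $u=-\chi_0$.
\end{ex}

\begin{ex}[Continuum Potts model]
Let $c\geq2$, $u_{aa}=0$, and let the $u_{ab}$, $a\neq b$, be one nonnegative function which is positive at $0$. If the support of $\core$ is small enough, several phases coexist at large activity~\cite{GH96}.
\end{ex}

\subsection{The phase rule} We denote by $\Hs^\sigma$ the $\sigma$-dimensional Hausdorff measure.

\begin{theo}[Gibbs phase rule]\label{theo:rule}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item For $u$ in a residual subset of $\U$, we have $\Theta_{c+3}(u)=\emptyset$ and
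\[
\dim_{\mathrm H}\Theta_p(u)\leq c+2-p,\qquad 2\leq p\leq c+2.
\]
\item For $u$ in a dense subset of $\U$, we have $\Theta_{c+3}(u)=\emptyset$, and $\Theta_p(u)$ has $\sigma$-finite $\Hs^{c+2-p}$ measure for $2\leq p\leq c+2$. In particular $\Theta_{c+2}(u)$ is at most countable.
\end{enumerate}
\end{theo}

For a generic one-component system there are thus never four phases, triple points form a set of dimension zero, and the phase is unique outside a set of dimension at most one.

\subsection{Recovery from the pair function} Let $\Urec$ be the set of $u\in\U$ with the following property: for \emph{every} $\theta\in\Theta$, two elements $P,P'$ of $\bG(u,\theta)$ such that $g^P_{11}=g^{P'}_{11}$ on $(0,1)$ are equal.

\begin{theo}[The pair function determines the state]\label{theo:rec}
The set $\Urec$ is residual. More generally, for every compact set $\C\subset\U$, the set $\{v\in\U:v+\C\subset\Urec\}$ is residual.
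\end{theo}

\begin{rk}[On the scope of the results]
Both theorems concern generic potentials, and do not decide the case of a prescribed one. Hard cores and infinite tails are not covered. Neither is the mean-field scaling of~\cite{Rey18}, in which the cycles of interactions used below disappear in the limit. We bound the size of coexistence sets, and do not prove that they are smooth or nonempty. For recent existence results with long-range radial potentials, see~\cite{OAI26}.
\end{rk}

\subsection{Sketch of the proof of Theorems~\ref{theo:rule} and~\ref{theo:rec}} The mutual distances of $d+2$ points of $\R^d$ satisfy one relation. We add to the potential one small wave packet for each of these distances but one, with frequencies proportional to the normal vector of the relation. We then test the pair function against the missing packet. The result is expanded into finitely many graphs, with coefficients which are smooth whatever the phase. A dilation removes the non-resonant graphs, and the complete graph dominates the remaining ones. This gives $\rho_{d+2}$ at a prescribed configuration. A simpler resonance gives $\rho_{n+1}$ from $\rho_n$, and Baire's theorem leads to Theorem~\ref{theo:rec}.

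Equilibrium stresses are a classical tool of rigidity theory~\cite{Con82}, and rigid clusters are known to leave singularities in the pair function of hard spheres~\cite{Sti71}. The new point is to design such resonances so as to recover the whole state. The passage from Theorem~\ref{theo:rec} to Theorem~\ref{theo:rule} is convex analysis. It follows the ideas of~\cite{Isr79,IP84}, and of Bernard and Contreras~\cite{BC08} in Lagrangian dynamics.

\section{Correlation functions with a small oscillating potential}\label{s:osc}

In this section we fix compact sets $\C\subset\U$ and $K\subset\Theta$, and a neighbourhood $\V$ of $0$ in $\U$. We consider $u\in\C$, $\theta\in K$, a perturbation $\psi\in\U$ with $\|\psi\|_\infty\leq2\epsilon\leq1$, and $P\in\bG(u+\psi,\theta)$. \emph{All estimates are uniform in $u$, $\theta$ and $P$.}

\subsection{A finite graph expansion} For $x\in E^k$, define
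\[
A_k(x):=z^xe^{-\beta U_u(x)}\,\Exp_P\prod_ib_u(x_i,\omega).
\]
This function is symmetric and isometry invariant. The perturbation $\psi$ enters it only through $P$. By Lemma~\ref{lem:apriori}~(i), the derivatives of $A_k$ of any given order are therefore bounded \emph{independently of $\psi$}.

\begin{lem}[Expansion in $\psi$]\label{lem:exp}
For $n\geq1$ and $m\geq0$, uniformly in $x_1,\dots,x_n$ and $\psi$,
\begin{multline*}
\rho_n^P(x_1,\dots,x_n)=O(\epsilon^{m+1})\\+\sum_{k=0}^m\frac1{k!}\sum_H\int_{E^k}\prod_{i<j}\frac{(-\beta\psi(x_i,x_j))^{H_{ij}}}{H_{ij}!}\,A_{n+k}(x_1,\dots,x_{n+k})\,\dd x_{n+1}\cdots\dd x_{n+k}.
\end{multline*}
Here $H$ runs over the loopless multigraphs on $\{1,\dots,n+k\}$, with multiplicities $H_{ij}$ and at most $m$ edges, in which each vertex is connected to one of the \emph{roots} $1,\dots,n$. In particular, $\rho_n^P=A_n+O(\epsilon)$.
\end{lem}

\begin{proof}
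Let $f:=e^{-\beta\psi}-1=O(\epsilon)$. For finite tuples $Y$ and $X$ with concatenation $YX$, set
\[
T(Y,X):=z^{YX}e^{-\beta U_u(YX)}\,\Exp_P\Big[\prod_{x\in YX}b_u(x,\omega)\prod_{y\in\omega}(1+f_X(y))\Big],
\]
where $f_X(y):=\prod_{x\in X}(1+f(x,y))-1$. For tuples of bounded length, $T$ is bounded by Lemma~\ref{lem:apriori}~(i). Moreover $T(Y,\emptyset)=A_{|Y|}(Y)$, and
\[
\rho_n^P(x)=\prod_{i<j}(1+f(x_i,x_j))\,T(\emptyset,x).
\]

We have $|f_X|\leq C\epsilon$, and $f_X$ vanishes at distance at least $1$ from $X$. Let $N$ be the number of particles of $\omega$ within distance $1$ of $X$. Expand $\prod_{y\in\omega}(1+f_X(y))$ as a sum over subsets of $\omega$. The subsets with more than $m$ elements contribute at most $\epsilon^{m+1}(1+C)^N$, hence $O(\epsilon^{m+1})$ to $T$. To the other subsets we apply~\eqref{eq:GNZ} for the potential $\phi_{u+\psi}$, and get
\begin{multline*}
T(Y,X)=O(\epsilon^{m+1})\\+\sum_{l=0}^m\frac1{l!}\int_{E^l}\prod_{y\in X'}f_X(y)\prod_{\{y,y'\}\subset X'}(1+f(y,y'))\;T(YX,X')\,\dd X'.
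\end{multline*}
We iterate this identity $m+1$ times. A term whose last tuple is still nonempty carries at least $m+1$ factors $f_X$, so it is $O(\epsilon^{m+1})$.

In the other terms we expand the products into monomials in $f$. This yields the simple graphs in which each vertex is connected to a root, the successive tuples being the sets of vertices at graph distance $1,2,\dots$ from the roots. Summing over the ways of distributing $k$ labels among these tuples turns the product of the factors $1/l!$ into $1/k!$. It remains to expand $f$ in powers of $\psi$ and to discard the terms of degree larger than $m$.
\end{proof}

\subsection{Wave packets} Fix a smooth function $\chi:\R\to[0,1]$, supported in $(-1,1)$ and equal to $1$ on $[-1/2,1/2]$. We let $\lambda\to+\infty$ and set
\[
s:=\lambda^{-3/4},\qquad\epsilon:=\lambda^{-\kappa},\qquad w_{\ell,\tau}(r):=\chi\Big(\frac{\log(r/\ell)}s\Big)e^{\ii\lambda\tau\log(r/\ell)},
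\]
for $\ell\in(0,1)$ and $\tau\in\R$. Notice that $\lambda s\to+\infty$ while $\lambda s^2\to0$.

The entries of our perturbations $\psi$ are finite sums of functions $\epsilon(w_{\ell,\tau}+\overline w_{\ell,\tau})(|x|)$, with distinct values of $\ell$. For large $\lambda$ their supports are disjoint, so that $\|\psi\|_\infty\leq2\epsilon$. Besides, $\|\psi\|_{C^r}=O(\epsilon\lambda^r)$. The neighbourhood $\V$ contains a ball for some $C^r$ norm. We always take $\kappa>r$, so that $\psi\in\V$ for large $\lambda$.

A quantity is called \emph{negligible} if it is $O(\lambda^{-q})$ for all $q$. We shall use the following criterion. Consider an integral $\int e^{\ii\lambda\Phi}G$ with $G$ supported in a fixed compact set. Let $D$ be a vector field with affine coefficients such that $D\Phi$ is a nonzero constant and $D^qG=O(s^{-q})$ for all $q$. Integrating by parts $q$ times gives the bound $O((\lambda s)^{-q})$, so the integral is negligible.

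\subsection{From two particles to $d+2$ particles} Let $\Ed$ be the set of the $M:=\binom{d+2}2$ pairs in $\{1,\dots,d+2\}$. Let $\T_{d+2}$ be the set of $(d+2)$-tuples of particles of species $1$ with mutual distances in $(0,1)$. We define
\[
L(x):=(\log|x_i-x_j|)_{\{i,j\}\in\Ed}\in\R^\Ed .
\]
More generally, let $H$ be a connected simple graph on $\{1,\dots,k\}$ whose edges are labelled bijectively by $\Ed$. We denote by $L^H(x)\in\R^\Ed$ the vector of the logarithms of its edge lengths.

\begin{lem}[Generic frameworks]\label{lem:geo}
For almost every $X\in\T_{d+2}$, the following holds with $t:=L(X)$.
\begin{enumerate}[label=(\roman*)]
\item The mutual distances in $X$ are distinct. Any $(d+2)$-tuple with the same unordered list of distances is congruent to $X$ up to relabelling.
\item Near $X$, the map $L$ is a submersion onto a smooth hypersurface. If $\tau\neq0$ is normal to it at $t$, then any $n\in\Z^\Ed$ with $n\cdot\tau=0$ has all its entries equal.
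\item If $H$ is not the complete graph on $d+2$ vertices, then as $s\to0$,
\[
\mathrm{Leb}\{(x_2,\dots,x_k):|L^H(0,x_2,\dots,x_k)-t|_\infty<s\}=o(s^{M-1}).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Boutin and Kemper~\cite{BK04} proved that, outside the zero set of a nonzero polynomial, a configuration of $n\geq d+2$ points of $\R^d$ is determined by the unordered list of its distances, up to isometry and relabelling.

(ii) Say that a tuple is in general position if any $d+1$ or fewer of its points are affinely independent. A vector $(\tau_{ij})$ is orthogonal to the range of $\dd L^H(x)$ if and only if $\sigma_{ij}:=\tau_{ij}/|x_i-x_j|^2$ is a \emph{stress}, which means that
\begin{equation}\label{eq:stress}
\sum_{j:\{i,j\}\in H}\sigma_{ij}(x_i-x_j)=0\qquad\text{for every vertex }i.
\end{equation}
For $d+2$ points in general position, the relations $\sum\alpha_i=0$, $\sum\alpha_ix_i=0$ define a line. It is spanned by a vector $\alpha(x)$ of signed minors, which are nonzero polynomials in $x$. For the complete graph, \eqref{eq:stress} says that each row of the symmetric matrix $(\sigma_{ij})$, completed by $\sigma_{ii}:=-\sum_{j\neq i}\sigma_{ij}$, lies on this line. The stresses are thus the multiples of $(\alpha_i\alpha_j)$. Hence $\dd L$ has constant rank $M-1$ near $X$, which gives the first claim, with
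\[
\tau_{ij}=\alpha_i\alpha_j|X_i-X_j|^2.
\]

For fixed $n$, the quantity $n\cdot\tau$ is a polynomial in $X$. Suppose that it vanishes identically. Place three points $i,j,k$ on a line at abscissae $0,p,p+q$, and the others so that the tuple spans $\R^d$ affinely. Then $\alpha$ is supported on $\{i,j,k\}$, where it is proportional to $(q,-p-q,p)$. So $(\tau_{ij},\tau_{jk},\tau_{ik})$ is a nonzero multiple of $(p,q,-p-q)$, and the other entries of $\tau$ vanish. As $p,q>0$ are arbitrary, we get $n_{ij}=n_{jk}=n_{ik}$ for every triangle, so $n$ is constant. The other vectors $n$ thus exclude only a null set of $X$.

(iii) Let $x$ be in general position, and suppose that $H$ carries a nonzero stress. By~\eqref{eq:stress}, each vertex of the support of this stress has degree at least $d+1$ in the support. The support then has at least $d+2$ vertices and at least $M$ edges, with equality only for the complete graph on $d+2$ vertices. Since $H$ is connected and has $M$ edges, this is impossible. So $L^H$ is a submersion almost everywhere.

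Restrict the Lebesgue measure to the bounded set where $x_1=0$ and all edges are shorter than $1$. Its image under $L^H$ has a density $\nu\in L^1(\R^\Ed)$. For any such density, $\int_{B(t,r)}\nu=o(r^{M-1})$ for all $t$ outside an $\Hs^{M-1}$-null set~\cite[Section~2.4.3]{EG92}. By (ii), the preimage of this set under $L$ is Lebesgue-null. There are finitely many graphs $H$, which completes the proof.
\end{proof}

\begin{prop}[Recovery of $\rho_{d+2}$]\label{prop:base}
Let $X$ be as in Lemma~\ref{lem:geo}, and $\eta>0$. There exists $\psi\in\V$ such that, for all $u\in\C$, $\theta\in K$ and $P,P'\in\bG(u+\psi,\theta)$,
\[
g^P_{11}=g^{P'}_{11}\text{ on }(0,1)\quad\Longrightarrow\quad|\rho^P_{d+2}(X)-\rho^{P'}_{d+2}(X)|<\eta.
\]
\end{prop}

\begin{proof}
For $e=\{i,j\}\in\Ed$, let $w_e$ be the packet with $\ell=|X_i-X_j|$ and frequency $\tau_e$. Let $e_0:=\{1,2\}$ and take $\kappa\geq M$. We define
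\[
\psi_{11}(x):=\epsilon\sum_{e\neq e_0}(w_e+\overline w_e)(|x|),\qquad J(P):=\int_{\R^d}w_{e_0}(|x|)\,g^P_{11}(|x|)\,\dd x,
\]
and set the other entries of $\psi$ to $0$.

We insert Lemma~\ref{lem:exp} in $J(P)$, with $n=2$ and $m=M-1$, and expand each factor $\psi$ into packets. Up to $O(\epsilon^M)$, we obtain a finite linear combination of integrals over $(x_2,\dots,x_k)$, with $x_1=0$ and all particles of species $1$. Each of them is indexed by a connected multigraph with at most $M$ edges. One edge $\{1,2\}$ carries $w_{e_0}$, and every other edge carries some $w_e$ or $\overline w_e$ with $e\neq e_0$. The integrand is the product of these packets and $A_k$.

\emph{Step 1: non-resonant graphs.} Let $n_e$ be the number of factors $w_e$ minus the number of factors $\overline w_e$, so that $n_{e_0}=1$. The dilation field $D=\sum_jx_j\cdot\nabla_j$ satisfies $D\log|x_i-x_j|=1$. It therefore maps the phase to the constant $n\cdot\tau$, and the integral is negligible unless $n\cdot\tau=0$.

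In that case, Lemma~\ref{lem:geo}~(ii) gives $n_e=1$ for all $e$. Since there are at most $M$ edges, each $w_e$ appears exactly once and no $\overline w_e$ appears. The graph is simple, because the packets have disjoint supports. We are left with the terms
\begin{equation}\label{eq:res}
\frac{(-\beta\epsilon)^{M-1}}{(k-2)!}\int\prod_{e\in\Ed}\chi\Big(\frac{L^H_e(x)-t_e}s\Big)\,e^{\ii\lambda\tau\cdot(L^H(x)-t)}A_k(x)\,\dd x_2\cdots\dd x_k,
\end{equation}
where $H$ is labelled bijectively by $\Ed$ and its edge $\{1,2\}$ has label $e_0$.

\emph{Step 2: incomplete graphs.} If $H$ is not the complete graph on $d+2$ vertices, then~\eqref{eq:res} is $o(\epsilon^{M-1}s^{M-1})$ by Lemma~\ref{lem:geo}~(iii).

\emph{Step 3: the complete graph.} If the labelling is not induced by a permutation of the vertices, the equation $L^H(x)=t$ has no solution, by Lemma~\ref{lem:geo}~(i). By compactness, \eqref{eq:res} then vanishes for large $\lambda$. The $2\,d!$ other labellings all give the same integral, by the symmetry and translation invariance of $A_{d+2}$. So we may assume that $L^H=L$.

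The solutions of $L(x)=t$ are congruent to $X$. By compactness, any $x$ in the support of the integrand is congruent to a tuple at distance $o(1)$ from $X$. This has two consequences. First, $A_{d+2}(x)=A_{d+2}(X)+o(1)$. Second, $L(x)$ lies on the hypersurface of Lemma~\ref{lem:geo}~(ii), at distance $O(s)$ from $t$, so that
\[
\lambda\tau\cdot(L(x)-t)=O(\lambda s^2)=o(1).
\]
The integral in~\eqref{eq:res} thus equals $V_\lambda(A_{d+2}(X)+o(1))$, where $V_\lambda$ is the integral of the product of the cutoffs. Since $L$ is a submersion onto a hypersurface, $V_\lambda\geq c_0s^{M-1}$ for some $c_0>0$.

\emph{Conclusion.} As $\kappa\geq M$, we have $\epsilon^M=o(\epsilon^{M-1}s^{M-1})$. Recalling that $A_{d+2}=\rho^P_{d+2}+O(\epsilon)$, we have shown that
\[
\rho^P_{d+2}(X)=\frac{J(P)}{2(-\beta\epsilon)^{M-1}V_\lambda}+o(1).
\]
The first term on the right depends on $P$ only through the restriction of $g^P_{11}$ to $(0,1)$. It suffices to take $\lambda$ large.
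\end{proof}

\subsection{From $n$ particles to $n+1$ particles} For $n\geq d+2$, we define $\T_{n+1}$ by induction. It is the set of pairs $(X,Y)\in\T_n\times E$ such that the position of $Y$ differs from those of $X$, and lies at distance less than $1$ from at least $d+1$ particles of $X$. The sets $\T_n$ are open.

\begin{prop}[Recovery of $\rho_{n+1}$]\label{prop:step}
For almost every $(X,Y)\in\T_{n+1}$, whatever $\C$, $K$, $\V$ and $\eta>0$, there exists $\psi\in\V$ such that, for all $u\in\C$, $\theta\in K$ and $P,P'\in\bG(u+\psi,\theta)$,
\[
\rho_n^P=\rho_n^{P'}\text{ near }X\quad\Longrightarrow\quad|\rho^P_{n+1}(X,Y)-\rho^{P'}_{n+1}(X,Y)|<\eta.
\]
Here ``near $X$'' refers to any neighbourhood of $X$ fixed in advance.
\end{prop}

\begin{proof}
After relabelling, $\ell_i:=|X_i-Y|<1$ for all $i\in I:=\{1,\dots,d+1\}$. We may assume that $(X,Y)$ is in general position and has distinct mutual distances.

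\emph{Step 1: a generic condition.} We may also assume that, for any map $\pi:I\to I$ other than the identity, the system
\begin{equation}\label{eq:tri}
|y-X_i|=\ell_{\pi(i)},\qquad i\in I,
\end{equation}
has no solution. Indeed, let $T$ be the linear map defined by $T(X_i-X_1)=X_{\pi(i)}-X_{\pi(1)}$, $i\in I$. Subtracting the squared equations gives $y=T^*Y+y_0$, where $y_0$ depends only on $X$. The first equation becomes
\[
|T^*Y+y_0-X_1|^2=|Y-X_{\pi(1)}|^2.
\]
If it holds for all $Y$, then $T$ is orthogonal. Since the distances are distinct, $\pi$ then preserves each pair in $I$, and is the identity because $|I|\geq3$. For any other $\pi$, the equation fails for almost every $Y$.

When $\pi$ is the identity, the same subtraction shows that if~\eqref{eq:tri} holds up to $O(s)$, then $y=Y+O(s)$.

\emph{Step 2: the perturbation.} Let $v_i:=(X_i-Y)/\ell_i^2$ for $i\in I$. Any $d$ of these vectors are linearly independent. So there are nonzero numbers $\tau_i$ such that the vectors $\xi_i:=\tau_iv_i$ sum to $0$, while no proper nonempty subfamily does. Let $w_i:=w_{\ell_i,\tau_i}$ and take $\kappa>d(n+1)$. We let $\psi$ be the sum over $i\in I$ of the functions $\epsilon(w_i+\overline w_i)$, placed in the entries indexed by the unordered pair of species $\{a(X_i),a(Y)\}$. Define
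\[
J(P):=\int\prod_{j=1}^n\chi\Big(\frac{|x_j-X_j|}s\Big)\exp\Big(-\ii\lambda\sum_{i\in I}\xi_i\cdot(x_i-X_i)\Big)\rho_n^P(x)\,\dd x,
\]
where $x_j$ has the species of $X_j$. We insert Lemma~\ref{lem:exp} with $m=d+1$.

\emph{Step 3: only the star remains.} Since the distances are distinct, graphs with an edge between two roots contribute $0$ for large $\lambda$. Consider a connected component of another graph, and let $I'$ be its intersection with $I$. Translating all the vertices of this component together leaves the factors $\psi$ unchanged. It changes the phase of the test function at the constant rate $-\sum_{i\in I'}\xi_i$. The term is therefore negligible unless all of $I$ lies in one component.

That component has at most $d+1$ edges, hence at most $d+2$ vertices, and it contains a vertex $y$ which is not a root. So it is the star joining $y$ to the $d+1$ roots of $I$, and the graph has no other edge.

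\emph{Step 4: evaluation.} We expand the factors $\psi(x_i,y)$ into packets. By Step~1 and compactness, for large $\lambda$ the only nonzero terms are those in which the edge $\{i,y\}$ carries $w_i$ or $\overline w_i$ for each $i$. We record this choice by a sign $\sigma_i=\pm1$. In these terms $y$ has the species of $Y$, and $y=Y+O(s)$.

Write $x_j=X_j+sx_j'$ and $y=Y+sy'$. The variables $(x',y')$ stay bounded, and $A_{n+1}(x,y)=A_{n+1}(X,Y)+O(s)$. The product of the cutoffs converges uniformly to
\[
G(x',y'):=\prod_{j=1}^n\chi(|x_j'|)\prod_{i\in I}\chi(v_i\cdot(x_i'-y')),
\]
which is compactly supported and has a positive integral. The total phase is
\[
\lambda s\sum_{i\in I}\big((\sigma_i-1)\,\xi_i\cdot x_i'-\sigma_i\,\xi_i\cdot y'\big)+O(\lambda s^2).
\]
If all the signs are positive, the linear part vanishes. Otherwise it does not, and the rescaled integral tends to $0$ by the Riemann--Lebesgue Lemma. The remainder $O(\epsilon^{d+2})$ is $o(\epsilon^{d+1}s^{d(n+1)})$, so that
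\[
\rho^P_{n+1}(X,Y)=\frac{J(P)}{(-\beta\epsilon)^{d+1}s^{d(n+1)}\int G}+o(1).
\]
For large $\lambda$, $J(P)$ depends only on the values of $\rho_n^P$ in the given neighbourhood of $X$.
\end{proof}

\section{Proof of Theorems~\ref{theo:rule} and~\ref{theo:rec}}\label{s:pf}

We write $K_j:=[1/j,j]^{c+1}$ for $j\geq1$.

\subsection{Identification of the state} The sets $\T_n$ contain only well connected tuples, but they suffice to determine a Gibbs measure.

\begin{lem}[Connected tuples determine the state]\label{lem:ident}
Let $P,P'\in\G(u,\theta)$. If $\rho_n^P=\rho_n^{P'}$ on $\T_n$ for all $n\geq d+2$, then $P=P'$.
\end{lem}

\begin{proof}
The energy $U_u$ is finite on $\T_n$. By~\eqref{eq:rho} and continuity, $m_P=m_{P'}$ on the closure of $\T_n$.

Take a finite path of particles of species $1$, with steps shorter than $1$. Let $S$ be the tuple obtained by repeating each of its particles $d+2$ times in a row, and let $O\subset E$ be the set of particles at distance less than $1$ from $S$. For all $k\geq0$ and $y\in O^k$, the tuple $(S,y)$ lies in the closure of some $\T_n$.

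The function $W(\omega):=\prod_{x\in S}b_u(x,\omega)$ depends only on the restriction of $\omega$ to $O$. It is almost surely positive under $P$ and $P'$, since no particle sits at a given position. By~\eqref{eq:GNZ}, the $k$-th factorial moment measure of the finite measure $W\cdot P$ has density
\[
z^ye^{-\beta U_u(y)}\prod_{x\in S}\prod_{j=1}^ke^{-\beta\phi_u(x,y_j)}\;m_P(S,y).
\]
On $O^k$, this is also the density for $W\cdot P'$, including for $k=0$. By Lemma~\ref{lem:apriori}~(i), $2^{\omega(O)}$ is integrable under both measures. Their generating functionals on $O$ are then absolutely convergent series in the factorial moment measures, and so they coincide.

Thus $W\cdot P=W\cdot P'$ on the $\sigma$-field of events in $O$. Dividing by $W$, we get $P=P'$ on this $\sigma$-field. Finally, the path can be chosen so that $O$ contains any given bounded set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:rec}]
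For each $n\geq d+2$, choose a countable dense set $D_n\subset\T_n$ of tuples to which Proposition~\ref{prop:base} applies if $n=d+2$, and Proposition~\ref{prop:step} if $n>d+2$. For $X\in D_n$ and $j\geq1$, let $F_{X,j}$ be the set of $u$ for which there exist $\theta\in K_j$ and $P,P'\in\bG(u,\theta)$ such that $|\rho^P_n(X)-\rho^{P'}_n(X)|\geq1/j$ and
\[
\begin{cases}g^P_{11}=g^{P'}_{11}\text{ on }(0,1)&\text{if }n=d+2,\\ \rho^P_{n-1}=\rho^{P'}_{n-1}\text{ on }\T_{n-1}&\text{if }n>d+2.\end{cases}
\]
This set is closed by Lemma~\ref{lem:apriori}~(ii). As $\C$ is compact, $F_{X,j}-\C$ is closed too. For any $v\in\U$, the propositions applied to the compact set $v+\C$ give arbitrarily small $\psi$ such that $v+\psi\notin F_{X,j}-\C$. So $F_{X,j}-\C$ is nowhere dense.

Let $v$ lie outside these countably many sets, and let $u\in v+\C$. Then $u$ belongs to no $F_{X,j}$. If $P,P'\in\bG(u,\theta)$ have the same pair function $g_{11}$ on $(0,1)$, induction on $n$ and continuity give $\rho^P_n=\rho^{P'}_n$ on $\T_n$ for all $n\geq d+2$. Lemma~\ref{lem:ident} shows that $P=P'$.
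\end{proof}

\subsection{Coexistence sets} For $h\in\U$ or $h=\phi_u$, the associated energy per unit volume is
\[
\langle h,P\rangle:=\frac12\sum_{a,b}\int_{\R^d}h_{ab}(x)\,g^P_{ab}(|x|)\,\dd x.
\]
It is finite for the Gibbs measures considered here, since $g^P_{ab}\leq Ce^{-\beta\core}$. For $h=(h_1,\dots,h_k)\in\U^k$ and $t\in\R^k$, we write $t\cdot h:=\sum_lt_lh_l$. The next lemma is proved in Appendix~\ref{s:app}.

\begin{lem}[Gibbs measures give subgradients]\label{lem:pressure}
Fix $u\in\U$ and $h\in\U^k$. There is a convex function $\pp$ on $(0,+\infty)\times\R^k\times\R^c$ such that, for any $P\in\bG(u+t\cdot h,\theta)$, the vector
\[
\mu(P):=\big(-\langle\phi_u,P\rangle,\ (-\langle h_l,P\rangle)_{l\leq k},\ (\rho^P_1(0,a))_{a\leq c}\big)
\]
belongs to $\partial\pp(\zeta)$, where $\zeta:=(\beta,\beta t,\log z_1,\dots,\log z_c)$.
\end{lem}

Let $S_{h,j}(u)$ be the set of $\theta\in K_j$ for which there exist $P_0,\dots,P_k\in\bG(u,\theta)$ with
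\[
\big|\det\big(\langle h_l,P_i\rangle-\langle h_l,P_0\rangle\big)_{1\leq i,l\leq k}\big|\geq1/j.
\]
By Lemma~\ref{lem:apriori}~(ii), the set $\{(u,\theta):\theta\in S_{h,j}(u)\}$ is closed. Consequently $S_{h,j}(u)$ is compact, and any open set containing it also contains $S_{h,j}(u')$ for all $u'$ close to $u$.

\begin{lem}[Size of coexistence sets]\label{lem:size}
Fix $u$, $h\in\U^k$ and $j$. For almost every $t\in\R^k$, the set $S_{h,j}(u+t\cdot h)$ is empty if $k>c+1$, and has finite $\Hs^{c+1-k}$ measure if $k\leq c+1$.
\end{lem}

\begin{proof}
We use the usual bound on the singular sets of a convex function~\cite{AK52,AAC92}, and recall the argument. For $R>0$, let
\[
\Sigma:=\{(\theta,t):|t|\leq R,\ \theta\in S_{h,j}(u+t\cdot h)\},
\]
and let $\Sigma'\subset\R^{c+1+k}$ be the image of this compact set under the diffeomorphism $(\theta,t)\mapsto\zeta$. By Lemma~\ref{lem:pressure}, for each $\zeta\in\Sigma'$ the set $\zeta+\partial\pp(\zeta)$ contains a $k$-dimensional simplex of $k$-volume at least $1/(j\,k!)$. Its $r$-neighbourhood thus has volume at least $c_0r^{c+1}$, with $c_0>0$ independent of $\zeta$.

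These sets are uniformly bounded. By the monotonicity of $\partial\pp$, the sets associated with $\zeta$ and $\zeta'$ are at distance at least $|\zeta-\zeta'|$. A $3r$-separated subset of $\Sigma'$ therefore has $O(r^{-c-1})$ elements, and $\Hs^{c+1}(\Sigma)<+\infty$.

If $k>c+1$, the projection of $\Sigma$ on the variable $t$ is Lebesgue-null. If $k\leq c+1$, Eilenberg's inequality~\cite[2.10.25]{Fed69} bounds the upper integral over $t$ of the $\Hs^{c+1-k}$ measures of the slices of $\Sigma$ by $C\Hs^{c+1}(\Sigma)$. We conclude by letting $R\to+\infty$.
\end{proof}

\subsection{Counting the phases}

\begin{proof}[Proof of Theorem~\ref{theo:rule}]
Fix a dense sequence $(h^l)_{l\geq1}$ in $\U$. We first show that, for $u\in\Urec$ and $k\geq1$,
\begin{equation}\label{eq:incl}
\Theta_{k+1}(u)\subset\bigcup_{h,j}S_{h,j}(u),
\end{equation}
where $h$ runs over the $k$-tuples of distinct terms of the sequence.

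Let $P_0,\dots,P_k$ be ergodic elements of $\G(u,\theta)$ in distinct orbits. The ergodic decompositions of $\overline P_0,\dots,\overline P_k$ are carried by disjoint sets, so these measures are linearly independent. Suppose that the linear forms $\langle\cdot,\overline P_i\rangle$ on $\U$ satisfy a nontrivial affine relation. Separating its positive and negative coefficients gives two distinct elements of the convex set $\bG(u,\theta)$ with the same pair functions on $(0,1)$. This contradicts $u\in\Urec$. So the continuous linear forms $\langle\cdot,\overline P_i\rangle-\langle\cdot,\overline P_0\rangle$, $1\leq i\leq k$, are linearly independent, and~\eqref{eq:incl} follows.

\emph{Proof of (i).} If $k>c+1$, the set of $u$ such that $S_{h,j}(u)=\emptyset$ is open, and it is dense by Lemma~\ref{lem:size}. If $k\leq c+1$, let $\sigma>c+1-k$ and $\eta>0$ be rational. Consider the set of $u$ such that $S_{h,j}(u)$ can be covered by open sets $O_i$ with $\sum_i(\operatorname{diam}O_i)^\sigma<\eta$. It is also open, and dense by the same lemma.

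The intersection of $\Urec$ with these countably many sets is residual, by Theorem~\ref{theo:rec}. For $u$ in this intersection, \eqref{eq:incl} shows that $\Theta_{k+1}(u)$ is empty if $k>c+1$, and has dimension at most $c+1-k$ otherwise. This is the claim, with $p=k+1$.

\emph{Proof of (ii).} For $t\in[-1,1]^{\mathbb N}$, let
\[
\Psi(t):=\sum_{l\geq1}\frac{2^{-l}\,t_l\,h^l}{1+\|h^l\|_{C^l}}.
\]
The map $\Psi$ is continuous, so its range $\C$ is compact. By Theorem~\ref{theo:rec}, the set of $v$ such that $v+\C\subset\Urec$ is dense. Fix such a $v$, let the $t_l$ be independent and uniformly distributed, and set $u:=v+\Psi(t)$.

The Hausdorff measures of $S_{h,j}(u)$ are Borel functions of $u$, being increasing limits of upper semicontinuous functions. By Fubini's Theorem and Lemma~\ref{lem:size}, almost surely and for all $h$ and $j$, the set $S_{h,j}(u)$ is empty if $k>c+1$, and has finite $\Hs^{c+1-k}$ measure otherwise. By~\eqref{eq:incl}, $u$ almost surely has the properties stated in (ii). It lies in any given neighbourhood of $v$ with positive probability, which completes the proof.
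\end{proof}

\section{Application to large deviations in the quotient space}\label{s:appl}

Let $c=1$, and let $\omega$ follow the grand canonical Gibbs distribution with parameters $(u,\theta)$ on the torus of side $R$. The \emph{empirical field} $\mathcal R_R$ is the law of a uniform random translate of the periodic extension of $\omega$. Its average $\overline{\mathcal R}_R$ over $O(d)$ does not depend on the position or the orientation of the system. It plays the role that the orbit of the empirical measure plays in~\cite{Rey18}.

\begin{cor}[Unique zero of the rate function]\label{cor:LDP}
The law of $\overline{\mathcal R}_R$ satisfies a large deviation principle for the weak topology, with speed $R^d$ and a good rate function. For $u$ in a residual subset of $\U$, and $\theta$ outside a subset of $(0,+\infty)^2$ of Hausdorff dimension at most $1$, this rate function has exactly one zero $P_\star$. The probability that $\overline{\mathcal R}_R$ lies outside a given neighbourhood of $P_\star$ then decays exponentially in $R^d$.
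\end{cor}

\begin{proof}
By Assumption~(RC), the potential $\phi_u$ is superstable, regular and non-integrably divergent at the origin. For such potentials, Georgii proved that the law of $\mathcal R_R$ satisfies a large deviation principle with a good rate function, in a topology finer than the weak one~\cite{Geo94}. He also proved that the zeros of this function are the tempered translation invariant Gibbs measures~\cite[Theorem~3.4]{Geo95}, that is, the elements of $\G(u,\theta)$.

The map $P\mapsto\overline P$ is weakly continuous. The Contraction Principle gives the first claim, with zero set $\{\overline P:P\in\G(u,\theta)\}$, which is nonempty. If $\theta\notin\Theta_2(u)$, all the ergodic components of elements of $\G(u,\theta)$ lie in one orbit, so this set is a singleton. We conclude with Theorem~\ref{theo:rule}~(i), and the fact that a good rate function is bounded away from $0$ on closed sets where it does not vanish.
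\end{proof}

\appendix
\section{A priori estimates on Gibbs measures}\label{s:app}

The estimates below are of the type introduced by Ruelle~\cite{Rue70}. We obtain them by a Lyapunov argument, in the spirit of~\cite{KPR12}. Assume that $\|u\|_\infty\leq m_0$ with $m_0\geq1$, that $\beta\in[\beta_-,\beta_+]$, and that the activities are bounded. For a bounded set $\Lambda\subset\R^d$, let $\gamma_\Lambda(\cdot|\omega)$ be the Gibbs kernel and $Z_\Lambda(\omega)$ the partition function. The empty configuration is given weight $1$, so that $Z_\Lambda\geq1$.

Tile $\R^d$ by cubes $\Delta_i$, $i\in\Z^d$, whose side $\delta$ is the inverse of an integer. Let $N_i$ be the number of particles in $\Delta_i$. Write $i\sim j$ if $i\neq j$ and the two cubes are at distance less than $1$. Each cube has $D=O(\delta^{-d})$ neighbours. Let $A:=\inf_{|x|\leq\delta\sqrt d}\core-m_0$ and $\alpha:=\beta_+m_0D$. By~(RC), we may fix $\delta$ so that $\beta_-(A-m_0D)\geq4\alpha$.

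We identify a finite union of cubes $\Lambda$ with its set of indices. Since $2N_iN_j\leq N_i^2+N_j^2$, the energy in $\Lambda$ with boundary condition $\omega$ is at least
\[
\sum_{i\in\Lambda}\Big(\frac A2N_i(N_i-1)-\frac{m_0D}2N_i^2\Big)-\frac{m_0}2\sum_{i\in\Lambda}\sum_{j\notin\Lambda,\,j\sim i}N_j^2.
\]
Summing over the particle numbers, we deduce that, for $i\in\Lambda$,
\begin{equation}\label{eq:Z}
Z_\Lambda(\omega)\,\gamma_\Lambda(e^{\alpha N_i^2}|\omega)\leq\exp\Big(C\,\#\Lambda+\frac\alpha{2D}\sum_{l\in\Lambda}\sum_{j\notin\Lambda,\,j\sim l}N_j^2(\omega)\Big).
\end{equation}
Both factors on the left are at least $1$, so each of them satisfies this bound.

Let $y_i:=\log\gamma_\Lambda(e^{\alpha N_i^2}|\omega)$. It is finite, and equals $\alpha N_i^2(\omega)$ for $i\notin\Lambda$. For $i\in\Lambda$, we use $\gamma_\Lambda=\gamma_\Lambda\gamma_{\Delta_i}$, the bound~\eqref{eq:Z} for a single cube, and H\"older's inequality. This gives $y_i\leq C+\frac1{2D}\sum_{j\sim i}y_j$. By iteration,
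\begin{equation}\label{eq:Lyap}
y_i\leq2C+\alpha\sum_{j\notin\Lambda}\Gamma(i-j)N_j^2(\omega),\qquad\Gamma:=\sum_{n\geq0}2^{-n}q^{*n},
\end{equation}
where $q$ is the uniform law on the neighbours of $0$. The function $\Gamma$ has total mass $2$ and decays exponentially.

\begin{proof}[Proof of Lemma~\ref{lem:apriori}]
(i) Since $P$ has finite intensity, the Borel--Cantelli Lemma shows that almost surely $N_j\leq|j|^{d+1}$ for all but finitely many $j$. The sum in~\eqref{eq:Lyap} therefore tends to $0$ as $\Lambda\uparrow\R^d$. For $T>0$, the Dobrushin--Lanford--Ruelle equations give
\[
\Exp_P\min(T,e^{\alpha N_0^2})\leq\Exp_P\min(T,e^{y_0}).
\]
Letting $\Lambda\uparrow\R^d$ and then $T\to+\infty$, we get $\Exp_Pe^{\alpha N_0^2}\leq e^{2C}$. The claim follows by H\"older's inequality.

(ii) The sequence is tight by (i), and any limit $P$ is isometry invariant with finite intensity. The functions $e^{-\beta_j\phi_{u_j}(x,\cdot)}$ are continuous, equal $1$ outside a fixed ball, and converge uniformly. Hence $b_{u_j}(x,\omega_j)\to b_u(x,\omega)$ whenever $\omega_j\to\omega$, where $b_{u_j}$ is taken at inverse temperature $\beta_j$. Part (i) provides uniform integrability. We may thus pass to the limit in~\eqref{eq:rho}, and in~\eqref{eq:GNZ} for $F$ bounded, continuous and compactly supported in $x$.
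\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pressure}]
For an integer $R$, let $\Lambda:=[-R,R)^d$, $\Lambda':=[-R+1,R-1)^d$ and $S:=\Lambda\setminus\Lambda'$. The Gibbs weight in $\Lambda$ is $e^{\zeta\cdot T_\Lambda}$, where $T_\Lambda$ lists the opposites of the energies associated with $\phi_u,h_1,\dots,h_k$, boundary terms included, and the particle numbers. The functions
\[
\pp_R(\zeta):=|\Lambda|^{-1}\log Z^\zeta_{\Lambda'}(\emptyset)
\]
are convex, and locally uniformly bounded by~\eqref{eq:Z}. Let $\pp$ be their limit along a subsequence.

Since the interaction has range $1$,
\[
1\geq\frac{Z_{\Lambda'}(\emptyset)}{Z_\Lambda(\omega)}=\gamma_\Lambda(\text{no particle in }S\,|\,\omega)=\gamma_\Lambda(1/Z_S\,|\,\omega)\geq e^{-\gamma_\Lambda(\log Z_S|\omega)}.
\]
We bound $\log Z_S$ by~\eqref{eq:Z}, and then $\gamma_\Lambda(\alpha N_j^2|\omega)\leq y_j$ by~\eqref{eq:Lyap}. For any translation invariant law $Q$ with $\Exp_QN_0^2<+\infty$, and any $\zeta$, this yields
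\begin{equation}\label{eq:bdry}
\Exp_Q\log Z^\zeta_\Lambda(\omega)=|\Lambda|\,\pp_R(\zeta)+O(R^{d-1}).
\end{equation}
Now let $P$ be a Gibbs measure for the parameter $\zeta$. By Jensen's inequality, for any $\zeta'$,
\[
\log Z^{\zeta'}_\Lambda(\omega)-\log Z^\zeta_\Lambda(\omega)\geq(\zeta'-\zeta)\cdot\gamma^\zeta_\Lambda(T_\Lambda|\omega).
\]
The expectation under $P$ of the right-hand side is $|\Lambda|(\zeta'-\zeta)\cdot\mu(P)+O(R^{d-1})$. Applying~\eqref{eq:bdry} with $Q=P$ at both $\zeta$ and $\zeta'$, we conclude that $\pp(\zeta')-\pp(\zeta)\geq(\zeta'-\zeta)\cdot\mu(P)$.
\end{proof}

\end{document}
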